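\documentclass[10pt,oneside,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\V{{\mathbb V}}
\newcommand\F{{\mathcal F}}
\newcommand\ii{{\mathrm i}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\tor{{\mathfrak t}}
\newcommand\kk{{\mathfrak k}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Generalized $G_2$-manifolds with large Betti numbers]{Weakly integrable generalized $G_2$-manifolds with large Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many topological types of compact $7$-manifolds with a weakly integrable generalized $G_2$-structure with respect to a closed $3$-form. For every $k\ge0$, structures of both even and odd type exist on the product of a circle with $N_k=k(S^2\times S^4)\,\sharp\,(k+1)(S^3\times S^3)$. Structures of even type exist on simply connected, irreducible manifolds with any second Betti number $k\ge3$. They all come from a Monge--Amp\`ere equation on a pair of dual polyhedra. We also obtain compact strong $G_2T$-manifolds which are not locally products, and Bismut Hermitian--Einstein structures on every $N_k$.
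\end{abstract}
\maketitle

\section{Introduction}

In Hitchin's generalized geometry \cite{Hi}, differential forms on a manifold $M$ are regarded as spinors for the bundle $TM\oplus T^*M$. In dimension $7$, Witt \cite{W} studied the reductions of this bundle to $G_2\times G_2$, called {\em generalized $G_2$-structures}. Such a structure consists of a metric $g$, a $2$-form $B$, a function $\phi$ (the dilaton) and two unit spinors $\Psi_\pm$. These data are encoded in an even or odd form $\rho$, which has a companion $\hat\rho$ of the opposite parity. Given a closed $3$-form $H$, the structure is {\em weakly integrable} if
\begin{equation}\label{weak}
d\rho+H\wedge\rho=\lambda\hat\rho
\end{equation}
for a constant $\lambda\neq0$. Its {\em type} is the parity of $\rho$.

Witt left the existence of compact examples open. Fino and Tomassini \cite{FT} found examples of odd type on quotients of $SU(2)\ltimes{\mathbb H}$, which are locally isometric to $S^3\times\R^4$. Equation \eqref{weak} also describes supersymmetric string backgrounds $AdS_3\times M$. The other compact solutions that we know of are the backgrounds $S^3\times K3$ and $S^3\times S^3\times S^1$, and spaces derived from these three models by quotients and torus dualities (see e.g. \cite{GR,Eb}).

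We will prove that there is no bound on the topology of compact solutions (Theorem \ref{main}). Put
$$
N_k=k(S^2\times S^4)\,\sharp\,(k+1)(S^3\times S^3).
$$
For every $k\ge0$, the manifold $N_k\times S^1$ carries weakly integrable structures of both types. For every $k\geq3$ there is a {\em simply connected} example of even type with $b_2=k$, whose metric is irreducible.

The two $G_2$-structures underlying a solution of \eqref{weak} are preserved by connections with closed skew-symmetric torsion, that is, they are {\em strong $G_2T$-structures}. According to the recent survey of Fino and Fowdar \cite{FF}, the first complete strong $G_2T$-structures which are not locally Riemannian products are the two non-compact ones constructed there. We obtain infinitely many compact ones (Corollary \ref{strong}).

In dimension $6$ the related notion is that of a {\em Bismut Hermitian--Einstein} structure, a pluriclosed Hermitian structure with zero Bismut--Ricci form. Inhomogeneous examples on $N_0$ are given in \cite{ALL,PR}. Apostolov, Lahdili, Lee and Rochon \cite{ALLR} constructed examples on $N_3$ and $N_5$ by gluing, and suggested that partial resolutions of orbifolds could give others. We will show, by a different method, that every $N_k$ has such a structure (Theorem \ref{BHE}).

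Section 2 contains the linear algebra. In section 3 we solve the equation
$$
\log\det D^2u+\la\nabla u,\beta\ra+\la\alpha,x\ra=\mbox{const}
$$
on a polyhedron $P$, with $-\nabla u$ mapping onto a second polyhedron $Q$, and prove smoothness on a compactification of $P$ which has the facets of both (Theorem \ref{MA}). Locally this is the equation of toric steady K\"ahler--Ricci solitons. Its link with generalized K\"ahler geometry and its symmetry under Legendre transform were studied by Apostolov, Barbaro, Streets and Ustinovskiy \cite{ABSU}. In section 4 we turn a solution into a compact solution of \eqref{weak}, using $T$-duality in the form of \cite{W,CG}. The construction was suggested by the description of $AdS_3$ backgrounds through $N=2$ coset models in \cite{GR}. Sections 5 and 6 contain the examples and their consequences.

Two points remain open. We have no simply connected example of odd type. Also, we use Witt's definition, in which the dilaton is a function. It is constant in the examples of \cite{FT}, and we do not claim this for ours.

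\section{Structure forms and $SU(4)$-structures}

For a vector space $U$, we let $U\oplus U^*$ act on $\Lambda U^*$ by contraction and wedge product, and we use the pairing $(v+\xi,v'+\xi')=\xi(v')+\xi'(v)$.

Let $\dim U=7$. A {\em structure form} and its {\em companion} are the two forms
$$
e^{-\phi}e^B\wedge(\Psi_+\otimes\Psi_-)^{ev},\qquad e^{-\phi}e^B\wedge(\Psi_+\otimes\Psi_-)^{od},
$$
taken in either order. By \cite[Corollary 2.5]{W}, after changing the phase of the complex volume form, the bispinors are exactly the forms
\begin{equation}\label{normal}
\begin{aligned}
(\Psi_+\otimes\Psi_-)^{ev}&=\re e^{\ii\theta-\ii\omega}-\im\psi\wedge\eta,\\
(\Psi_+\otimes\Psi_-)^{od}&=\im e^{\ii\theta-\ii\omega}\wedge\eta-\re\psi,
\end{aligned}
\end{equation}
where $\theta\in\R$ and $(\eta,\omega,\psi)$ is an $SU(3)$-structure compatible with $g$. The volume form of a structure form $\rho$ is ${\mathcal Q}(\rho)=8e^{-2\phi}{\rm vol}_g$. We will use the following facts.

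\begin{itemize}
\item[(F1)] The structure forms make up an open set, invariant under $\R^*\times Pin(7,7)$, on which $g$, $B$, $\phi$ and $\hat\rho$ depend smoothly on $\rho$. The companion and $\mathcal Q$ are $Pin(7,7)$-equivariant up to sign \cite[Section 2]{W}.
\item[(F2)] A limit of structure forms along which $\mathcal Q$ stays away from zero is a structure form. Indeed, the stable forms are those on which an invariant polynomial of degree $8$ does not vanish \cite{SK}. The structure forms are a union of components of this set, and on them the polynomial is a multiple of ${\mathcal Q}^4$.
\item[(F3)] If \eqref{weak} holds with $B=0$, then $\Psi_\pm$ are parallel for the metric connections $\nabla^\pm$ with torsion $\pm H$ \cite[Theorem 4.3]{W}.
\end{itemize}

\begin{lemma}\label{linear}
Let $(\tilde\omega,\tilde\psi)$ be an $SU(4)$-structure on $\R\oplus U$ with metric $dt^2+g$, and let $\theta\in\R$. Then
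$$
\re\big(e^{\ii\theta-\ii\tilde\omega}+\tilde\psi\big)=\hat\rho+dt\wedge\rho,
$$
where $\rho$ is an odd structure form on $U$ with metric $g$, $B=0$ and $\phi=0$.
\end{lemma}

\begin{proof}
Write $\tilde\omega=dt\wedge\eta+\omega$ and $\tilde\psi=-(dt+\ii\eta)\wedge\psi$. Then $(\eta,\omega,\psi)$ is an $SU(3)$-structure on $U$, and expanding the left-hand side gives \eqref{normal}.
\end{proof}

\section{Dual polyhedra and a Monge--Amp\`ere equation}

Let $V$ be a real vector space of dimension $n$. Consider two simple $n$-dimensional polyhedra with vertices,
\begin{align*}
P&=\{x\in V:\ \ell_i(x)=\la a_i,x\ra+c_i\ge0\ \mbox{ for all }i\},\\
Q&=\{y\in V^*:\ m_j(y)=\la y,b_j\ra+d_j\ge0\ \mbox{ for all }j\},
\end{align*}
with one inequality for each facet. We call $(P,Q)$ a {\em dual pair} if
\begin{itemize}
\item[(D1)] the cone $\mathcal C$ generated by the $b_j$ is dual to the cone generated by the $a_i$;
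\item[(D2)] there are $\alpha\in V^*$ and $\beta\in V$ with $\la a_i,\beta\ra=\la\alpha,b_j\ra=1$ for all $i,j$.
\end{itemize}
Then $\mathcal C$ is the recession cone of $P$ and its dual is that of $Q$. The measures $e^{-\la\alpha,x\ra}dx$ on $P$ and $e^{-\la y,\beta\ra}dy$ on $Q$ have finite moments of all orders.

We first compactify $P$. Let
$$
v(x)=\sup_{y\in Q}\Big(-\la y,x\ra-\sum_jm_j\log m_j\Big),\qquad E=D^2v.
$$
The map $-\nabla v$ identifies $V$ with the interior $Q^\circ$, with inverse $x=-\sum_j(1+\log m_j)b_j$. We recall the standard description of this map near the boundary \cite{Gu}, which does not require any integrality. Suppose that $q\in Q$ lies exactly on the facets $j\in J$, and choose affine coordinates on $V$ with $\partial/\partial x_j=b_j$ for $j\in J$. Then the functions $\tau_k=e^{-x_k}$ are coordinates on $Q$ near $q$, and $\tau_j=0$ defines the $j$-th facet. Moreover $v-\sum_Jd_jx_j$ is a smooth K\"ahler potential in complex variables with $|w_k|^2=\tau_k$. In these variables $D^2$ is the complex Hessian. Hence, on compact subsets of $Q$, every smooth function $F$ satisfies
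\begin{equation}\label{smoothF}
\pm D^2F\le CE,\qquad dF\otimes dF\le CE.
\end{equation}

Let $\sigma(x)$ be the maximum of $-\la y,x\ra$ over the vertices $y$ of $Q$. For $\xi\in\mathcal C$ and $y\in Q$ we have $-\la y,\xi\ra\le\sigma(\xi)$. So a convex function $F$ with $-\nabla F\in Q$ satisfies
\begin{equation}\label{growth}
F(x+\xi)\le F(x)+\sigma(-x)+\sigma(x+\xi),\qquad\xi\in\mathcal C.
\end{equation}
Also $v\ge\sigma-C$ by definition. Thus $v-\sigma$ is bounded on the unit neighbourhood of $P$, and by convexity $\nabla v$ is bounded on $P$. The closure $\Delta$ of $P$ in $Q$ is therefore compact.

Let $q\in\Delta$, with $J$ as above. If $\la a_i,b_j\ra>0$ for some $j\in J$, then $\ell_i\to+\infty$ at $q$. The other $\ell_i$ are smooth near $q$; let $I$ index those which vanish at $q$. They also vanish together at a point of $P$, so they are independent and we may take $x_i=\ell_i$ for $i\in I$. We call
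$$
(x_i,\tau_k),\qquad i\in I,\quad k\notin I,
$$
a {\em chart} at $q$. These charts make $\Delta$ a manifold with corners. It has one facet for each $a_i$ and one for each $b_j$, and the interior of each facet is a convex set. Constant vector fields on $V$, such as $\partial_\beta$, are smooth on $\Delta$.

Fix a convex function $f$ which vanishes on $[1,\infty)$ and such that $f(\ell)-\ell\log\ell$ is smooth on $[0,\infty)$. Put $u_0=v+\sum_if(\ell_i)$. If $u=u_0+\varphi$ with $\varphi\in C^\infty(\Delta)$, then in a chart
$$
u=\sum_{I}x_i\log x_i+\sum_Jd_jx_j+\tilde u,\qquad\tilde u\mbox{ smooth}.
$$
Introduce complex variables with $|\zeta_i|^2=x_i$. The matrix of $D^2u$ in the coframe $dx_i/\sqrt{x_i}$, $\sqrt{\tau_k}\,dx_k$ is conjugate, by a diagonal unitary matrix, to
\begin{equation}\label{matrix}
\begin{pmatrix}
\delta_{ii'}(1-\partial_{x_i}\tilde u)+\tilde u_{\zeta_i\bar\zeta_{i'}}&\tilde u_{\zeta_i\bar w_{k'}}\\[2pt]
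\tilde u_{w_k\bar\zeta_{i'}}&\tilde u_{w_k\bar w_{k'}}
\end{pmatrix}.
\end{equation}
We say that $u$ is {\em admissible} if \eqref{matrix} is positive definite at every point of $\Delta$. For example, $u_0$ is admissible. For admissible $u$ we set
\begin{gather*}
p=\nabla u,\qquad G=(D^2u)^{-1},\qquad L=G^{ab}\partial_a\partial_b+\partial_\beta,\\
\F(u)=\log\det D^2u+\la p,\beta\ra+\la\alpha,x\ra.
\end{gather*}
Thus $L$ is the linearization of $\F$.

\begin{lemma}\label{charts}
Let $u$ be admissible and $h=\F(u)$.
\begin{itemize}
\item[(a)] $h\in C^\infty(\Delta)$, and $-\nabla u$ is a diffeomorphism from $P^\circ$ onto $Q^\circ$.
\item[(b)] In a chart, put $|z_i|^2=e^{p_i}$ and $K=\sum_Ix_ip_i+\sum_Jd_jx_j-u$. Then $K$ is a smooth torus-invariant function of $(z,w)$, with $K_{z\bar z}>0$ and $K_{w\bar w}<0$. It satisfies
\begin{equation}\label{twisted}
\log\det K_{z\bar z}-\log\det(-K_{w\bar w})=\Gamma(z,w,DK),
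\end{equation}
where the smooth function $\Gamma$ depends only on $h$ and on the chart.
\item[(c)] In the variables $(z,w)$, $L$ is the restriction to invariant functions of a smooth elliptic operator. In particular $LF\le0$ at any local maximum of a smooth function $F$ on $\Delta$, boundary points included.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{matrix} and (D2), modulo smooth functions we have
$$
\log\det D^2u\equiv-\sum_I\log x_i-\sum_Jx_j,\quad \la p,\beta\ra\equiv\sum_I\log x_i,\quad\la\alpha,x\ra\equiv\sum_Jx_j.
$$
So $h$ is smooth. Since $u-\sigma$ is bounded on $P$, the conjugate $u^*(y)=\sup_P(-\la y,x\ra-u(x))$ is finite exactly on $Q$. As $u$ is strictly convex and its gradient blows up on $\partial P$, the second claim follows from \cite[Theorem 26.5]{Ro}.

(b) The quotients $|z_i|^2/x_i$ are smooth and positive. By admissibility, $(|z_i|^2,\tau_k)$ is another coordinate system on $\Delta$, and $K$ is smooth. In the variables $(p_i,x_k)$ we have $K_{p_i}=x_i$ and $K_{x_k}=d_k-p_k$, where $d_k$ stands for $0$ if $k\notin J$. If $u_{II},u_{II'},u_{I'I},u_{I'I'}$ are the blocks of $D^2u$, with $I'$ the complement of $I$, then
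\begin{equation}\label{blocks}
K_{pp}=u_{II}^{-1},\quad K_{px}=-u_{II}^{-1}u_{II'},\quad -K_{xx}=u_{I'I'}-u_{I'I}u_{II}^{-1}u_{II'}.
\end{equation}
On invariant functions $\partial_{p_i}=z_i\partial_{z_i}$ and $\partial_{x_k}=-w_k\partial_{w_k}$. This gives the two inequalities, and also \eqref{twisted} with
$$
\Gamma=-h+\sum_{k\notin I}\beta_kp_k+\la\alpha,x\ra-\sum_{k\notin I}x_k.
$$
Here the $x_j$, $j\in J$, cancel, while $x_i=z_iK_{z_i}$ and $p_k=d_k+w_kK_{w_k}$.

(c) In the variables $(p_i,x_k)$ the metric $D^2u$ equals $K_{pp}\oplus(-K_{xx})$. Moreover
\begin{equation}\label{Lp}
Lx_a=\beta_a,\qquad Lp_a=\partial_ah-\alpha_a.
\end{equation}
So $L$ is the sum of $(K_{z\bar z})^{-1}\partial_z\partial_{\bar z}-(K_{w\bar w})^{-1}\partial_w\partial_{\bar w}$ and a smooth vector field.
\end{proof}

\begin{theorem}\label{MA}
For every dual pair $(P,Q)$ there is an admissible function $u$ such that $\F(u)$ is constant.
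\end{theorem}

\begin{proof}
We apply the continuity method to
\begin{equation}\label{path}
\F(u)=h:=(1-r)\F(u_0)+c,\qquad r\in[0,1],\quad c\in\R.
\end{equation}
For $r=0$ we have the solution $u_0$. If $u=u_0+\varphi$ solves \eqref{path}, then by Lemma \ref{charts} the map $-\nabla u$ transports $e^{h-\la\alpha,x\ra}dx$ on $P$ to $e^{-\la y,\beta\ra}dy$ on $Q$. Comparing total masses shows that $c$ is bounded. Below, $C$ denotes constants independent of $r$ and $u$.

\smallskip
{\em Step 1: $|\varphi|\le C$, after adding a constant to $u$.} We follow the idea used for compact polytopes in \cite{BB}. Fix compact convex sets $P_0\subset P$ and $Q_0\subset Q$ which contain all the vertices and carry more than half of the respective masses, for all $r$. We have
$$
\int_{P_0}|\nabla u|^{n+1}dx\le C\int_Q|y|^{n+1}e^{-\la y,\beta\ra}dy\le C,
$$
and similarly for $u^*$ on $Q_0$. By Morrey's inequality the oscillations of $u$ on $P_0$ and of $u^*$ on $Q_0$ are bounded. There is $x_*\in P_0$ with $y_*=-\nabla u(x_*)\in Q_0$. Normalize $u(x_*)=0$, so that $u^*(y_*)=-\la y_*,x_*\ra$. Then $u$ is bounded on $P_0$ and $u^*$ is bounded on $Q_0$. The first bound and \eqref{growth} give $u\le\sigma+C$, and the second gives $u\ge\sigma-C$. Since $u_0-\sigma$ is bounded, the claim follows.

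\smallskip
{\em Step 2: $S=\tr(GE)\le C$.} This is a Chern--Lu type estimate. Let $\mu_1,\dots,\mu_n$ be the eigenvalues of $G\,D^2u_0$ and put $\Theta=-\partial_\beta\varphi$. Since $\F(u)-\F(u_0)$ is bounded,
\begin{equation}\label{theta}
\Theta=-\sum\log\mu_a+O(1).
\end{equation}
As $D^2u_0\ge E$, it follows that
\begin{equation}\label{barrier}
L(-\varphi)=\sum\mu_a-n+\Theta\ge\tfrac12\sum\mu_a-C\ge\tfrac12S-C.
\end{equation}

Let a subscript $\nu$ denote derivatives along a frame which is orthonormal for $D^2u$. In the coordinates $p$, the matrix $G$ is the Hessian of the Legendre transform of $u$, and $\log\det G=\la p,\beta\ra+\la\alpha,x\ra-h$. Differentiating this twice in $p$, as in \cite{Ca}, and using \eqref{Lp}, we get
\begin{equation}\label{LG}
LG=\sum_\nu G_\nu G^{-1}G_\nu-G\,(D^2h)\,G.
\end{equation}
On the other hand,
$$
LE-\sum_\nu E_\nu E^{-1}E_\nu=G^{ab}\big(\partial_a\partial_bE-\partial_aE\,E^{-1}\partial_bE\big)+\partial_\beta E\ge-C(S+1)E.
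$$
Indeed, the bracket is, up to sign, the curvature of the smooth K\"ahler metric defined by $v$, and $\partial_\beta E=D^2(\partial_\beta v)$ is controlled by \eqref{smoothF}. Applying \eqref{smoothF} also to $h$, we obtain
$$
LS\ge\sum_\nu\big|E^{1/2}G_\nu G^{-1/2}+E^{-1/2}E_\nu G^{1/2}\big|^2-C(S^2+S).
$$
The inner product of the $\nu$-th matrix with $E^{1/2}G^{1/2}$ is $S_\nu$, and $|E^{1/2}G^{1/2}|^2=S$. By Cauchy--Schwarz, $L\log S\ge-CS-C$. For a large constant $A$, \eqref{barrier} now gives $L(\log S-A\varphi)\ge S-C$. The function $S=Lv-\partial_\beta v$ is smooth on $\Delta$. So $S\le C$ at the maximum of $Se^{-A\varphi}$, and hence everywhere by Step 1.

By \eqref{smoothF} it follows that $LF$ is bounded for each fixed $F\in C^\infty(\Delta)$.

\smallskip
{\em Step 3: on the compact set $\Delta_i=\{\ell_i\le1\}$, the function $\kappa_i=G(a_i,a_i)/\ell_i$ satisfies}
\begin{equation}\label{kappa}
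\kappa_i\le1+C\sqrt{\ell_i}.
\end{equation}
We drop the index $i$. Near the facet $\ell=0$, the function $\kappa$ is a diagonal entry of the inverse of \eqref{matrix}. So it is smooth, and equal to $1$ on the facet. By \eqref{smoothF} and Step 2, $\kappa\le C$ where $\ell=1$. From \eqref{LG} and Cauchy--Schwarz we get $L\log G(a,a)\ge-CS\ge-C$. Since $L\ell=1$,
\begin{equation}\label{Lell}
L\log\ell=\frac{1-\kappa}{\ell},\qquad L\sqrt\ell=\frac{2-\kappa}{4\sqrt\ell}.
\end{equation}
Suppose that $\log\kappa-A\sqrt\ell$ has a positive maximum on $\Delta_i$. If $A$ is large, the maximum lies in $0<\ell<1$. At that point $\kappa-1>A\sqrt\ell$, and therefore
$$
0\ge\frac{\kappa-1}{\ell}-C-\frac{A}{4\sqrt\ell}\ge\frac34A-C.
$$
This is false for large $A$, which proves \eqref{kappa}. In particular
$$
\sum\mu_a=S+\sum_if''(\ell_i)\,\ell_i\kappa_i\le C.
$$

\smallskip
{\em Step 4: $C^{-1}D^2u_0\le D^2u\le CD^2u_0$ and $|\Theta|\le C$.} We have
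$$
\Theta=\partial_\beta v+\sum_if'(\ell_i)-\partial_\beta u.
$$
The functions $L\partial_\beta v$ and $L\partial_\beta u$ are bounded, by Step 2 and \eqref{Lp}. On $\Delta_i$, \eqref{kappa} and \eqref{Lell} give $Lf'(\ell_i)\ge-C\ell_i^{-1/2}$. Let $\varrho(\ell)$ be smooth for $\ell>0$, equal to $\sqrt\ell$ near $0$, and zero for $\ell\ge1$. The same formulas give $L\varrho(\ell_i)\ge\frac18\ell_i^{-1/2}-C$ on $\Delta_i$. Finally $L(-\varphi)\ge\Theta-n$. So, for large $A$,
$$
L\Big(\Theta+A\sum_i\varrho(\ell_i)-\varphi\Big)\ge\Theta-C
$$
away from the facets $\ell_i=0$. The function in brackets has no maximum on these facets, because $\sqrt{\ell_i}$ has infinite inward derivative there. Thus $\Theta\le C$ at its maximum, and hence everywhere. Together with \eqref{theta} and $\mu_a\le C$, this proves the claim.

\smallskip
{\em Step 5: near each $q\in\Delta$ we have $C^{-1}x_i\le|z_i|^2\le Cx_i$ for $i\in I$.} Work in a small fixed chart at $q$, and fix a small $\delta>0$. By Step 1 and convexity along coordinate lines, $p_k$ is bounded for $k\notin I$, and $p_i$ is bounded where $x_i=\delta$. Moreover
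$$
\partial_i^2u\ge\frac1{G(a_i,a_i)}\ge\frac1{x_i}-\frac C{\sqrt{x_i}}
$$
by \eqref{kappa}. Integrating from $x_i$ to $\delta$ gives $p_i-\log x_i\le C$. The bound on $\Theta$ shows that $\sum_I(p_i-\log x_i)$ is bounded. Hence each term is bounded.

\smallskip
{\em Step 6: higher derivatives.} By Step 5, $K$ is defined on a neighbourhood in $(z,w)$-space which does not depend on $u$, and smaller neighbourhoods correspond to neighbourhoods of $q$ of definite size. By Steps 4 and 5 and \eqref{blocks}, the matrices $K_{z\bar z}$ and $-K_{w\bar w}$ are uniformly positive and the complex Hessian of $K$ is bounded. Since $K$ is torus-invariant, with $K_{p_i}$ and $K_{x_k}$ bounded, it is bounded in $C^2$.

We now use the Liouville theorem of Streets and Warren \cite[Theorem 1.1 and Corollary 4.4]{SW}, in the following form. {\em A smooth entire solution of \eqref{twisted} with constant right-hand side, with bounded Hessian, and with $K_{z\bar z}$ and $-K_{w\bar w}$ uniformly positive, is a quadratic polynomial.} If only one group of variables occurs, this follows from the Evans--Krylov theorem.

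Suppose that $D^3K$ is not uniformly bounded on a smaller neighbourhood. Choose points maximizing the product of $|D^3K|$ with the distance to the boundary. Subtract the affine part of $K$ there, and rescale quadratically so that $|D^3K(0)|=1$. The new functions are defined on balls exhausting ${\mathbb C}^n$, have the same Hessian bounds, and satisfy $|D^3K|\le2$. The right-hand sides of their equations subconverge to a constant in $C^{1,1}_{loc}$. Schauder estimates for the differentiated equation give a limit in $C^3_{loc}$, which is smooth and contradicts the Liouville theorem.

So $K$ is bounded in $C^3$, and then in every $C^l$ by Schauder estimates. Since $x_i=z_iK_{z_i}$ and $K_{z\bar z}$ is uniformly positive, the change between the two coordinate systems and its inverse are bounded in every $C^l$. As $\Delta$ is compact, $\varphi$ is bounded in every $C^l(\Delta)$. With Step 4, this shows that the set of $r$ for which \eqref{path} has an admissible solution is closed.

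\smallskip
{\em Step 7: openness.} Let $m$ be the number of facets of $\Delta$. Let $Z$ be the closed manifold obtained from $\Delta\times T^m$ by collapsing each circle factor over the corresponding facet. We identify functions on $\Delta$ with invariant functions on $Z$. For these,
$$
\partial_{x_i}F=\int_0^1F_{\zeta_i\bar\zeta_i}(\dots,\sqrt\epsilon\,\zeta_i,\dots)\,d\epsilon.
$$
By this formula and \eqref{matrix}, $\varphi\mapsto\F(u_0+\varphi)$ is a smooth map from an open set of invariant functions in $C^{l+2,1/2}(Z)$ to invariant functions in $C^{l,1/2}(Z)$.

By Lemma \ref{charts}(c) and a partition of unity, $L$ extends to an invariant elliptic operator on $Z$ without zeroth order term. It has index zero, its kernel consists of the constants, and $1$ is not in its image. So $(\dot\varphi,\dot c)\mapsto L\dot\varphi-\dot c$ is onto, also on invariant functions. The implicit function theorem solves \eqref{path} for nearby $r$. If $l$ is large, the corresponding $K$ is of class $C^3$, hence smooth by elliptic regularity for \eqref{twisted}. Therefore \eqref{path} has an admissible solution for $r=1$.
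\end{proof}

\section{Weak integrability and torus actions}

Let $(P,Q)$ be a dual pair with $n=2$ or $n=3$, and with $\la\alpha,\beta\ra=1$. Put $W=V\oplus\R^{3-n}\oplus\R$ and write its points as $X=(x,s,t)$, where $s$ is absent if $n=3$. The space $\V=W\oplus W^*$ has signature $(4,4)$, and the elements
$$
\tilde\alpha=\alpha-dt\in W^*,\qquad\tilde\beta=\beta+\partial_t\in W
$$
span an isotropic plane. Let $\kk\subset\V$ be a maximal isotropic subspace containing this plane. Put $\tor=\V/\kk$, so that $\kk=\tor^*$, and denote classes in $\tor$ by a bar.

We call $\kk$ {\em unimodular} if the $\bar a_i$ and $\bar b_j$ generate a lattice $\Lambda\subset\tor$ of rank $4$ and, at each point of $\Delta$, the vectors $\bar a_i$ $(i\in I)$ and $\bar b_j$ $(j\in J)$ are part of a basis of $\Lambda$. In this case let $T=\tor/4\pi\Lambda$. Collapsing in $\Delta\times T$ the circle generated by $\bar a_i$ or $\bar b_j$ over the corresponding facet, we obtain a closed $T$-manifold $Y$ of dimension $n+4$.

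\begin{prop}\label{topology}
$Y$ is simply connected and $H_2(Y,\Z)=\Z^{m-4}$, where $m$ is the number of facets of $\Delta$.
\end{prop}

\begin{proof}
The complement of $Y^\circ=P^\circ\times T$ is a union of $m$ connected submanifolds of codimension $2$, whose meridians generate $\pi_1(Y^\circ)=\Lambda$. So $\pi_1(Y)=0$, and we have an exact sequence
$$
H_2(Y^\circ)\to H_2(Y)\to\Z^m\to\Lambda\to0.
$$
The first map is zero. Indeed, $H_2(Y^\circ)$ is generated by tori having a meridian as one factor, and these bound solid tori in $Y$.
\end{proof}

\begin{theorem}\label{construction}
Let $\kk$ be unimodular. Put $M=Y$ if $n=3$, and $M=Y\times S^1$ if $n=2$. Then $M$ has a weakly integrable generalized $G_2$-structure with respect to a closed non-zero $3$-form $H$. It is of even type if $\dim(\kk\cap W)$ is odd, and of odd type otherwise. The metric and $H$ are $T$-invariant. If $n=2$, the metric is a product and $H$ is a form on $Y$.
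\end{theorem}

\begin{proof}
Let $u$ be given by Theorem \ref{MA}, with $\F(u)=c$. On ${\mathcal B}=P^\circ\times\R^{4-n}\subset W$ consider $U=u+\frac12s^2+\frac12t^2$, and now write $p=\nabla U$. Then
\begin{equation}\label{MA4}
\log\det D^2U+\la p,\tilde\beta\ra+\la\tilde\alpha,X\ra=c.
\end{equation}
Let $X_k$ be affine coordinates on $W$, with associated dual bases $e_k\in W$ and $e^k\in W^*$.

On ${\mathcal B}\times W^*$, with fibre coordinates $\theta_k$, there is the K\"ahler $SU(4)$-structure
$$
\tilde\omega=\sum dX_k\wedge d\theta_k,\qquad\tilde\psi=(\det D^2U)^{-1/2}\bigwedge_k(dp_k+\ii\,d\theta_k).
$$
In its metric, the $t$-line is an orthogonal factor with metric $dt^2$. We let $\V$ act on forms, $e_k$ by $d\theta_k\wedge$ and $e^k$ by contraction with $\partial/\partial\theta_k$.

Choose an isotropic complement of $\kk$ and identify it with $\tor$. Then $\V=\tor\oplus\tor^*$ acts in the same way on forms on ${\mathcal B}\times\tor$. After a linear identification of $W^*$ with $\tor$, the two splittings of $\V$ differ by an element of $O(4,4)$. Let $\gamma\in Pin(4,4)$ be a lift of it, acting in the fibre directions. It is even exactly when $\dim(\kk\cap W)$ is even. Define
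\begin{align*}
\Xi_1&=\gamma\,e^{-\ii\tilde\omega}=\prod_k(1-\ii\,dX_k\wedge e_k\cdot)\,s_1,\\
\Xi_2&=\gamma\bigwedge_k(dp_k+\ii\,d\theta_k)=\prod_k(1-\ii\,dp_k\wedge e^k\cdot)\,s_2.
\end{align*}
Here $s_1$ and $s_2$ are constant forms on $\tor$, annihilated by $W^*$ and by $W$ respectively. The forms $\Xi_1,\Xi_2$ are closed, and
\begin{equation}\label{ann}
\big(\la\xi,dX\ra+\ii\,\xi\big)\cdot\Xi_1=0,\qquad\big(\la dp,\xi'\ra+\ii\,\xi'\big)\cdot\Xi_2=0
\end{equation}
for all $\xi\in W^*$ and $\xi'\in W$.

Since $\tilde\alpha,\tilde\beta\in\tor^*$, they act as $d\chi_1\wedge$ and $d\chi_2\wedge$ for linear functions $\chi_1,\chi_2$ on $\tor$. By (D2),
$$
\chi_1(\bar a_i)=\chi_2(\bar b_j)=0,\qquad\chi_1(\bar b_j)=\chi_2(\bar a_i)=1.
$$
So the forms
$$
\Phi_1=e^{-(\la\tilde\alpha,X\ra+\ii\chi_1)/2}\,\Xi_1,\qquad\Phi_2=e^{(\la p,\tilde\beta\ra-c+\ii\chi_2)/2}\,\Xi_2
$$
are defined on ${\mathcal B}\times T$. They are closed by \eqref{ann}. By \eqref{MA4},
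$$
\Phi_1+\Phi_2=e^{t/2}e^{-\la\alpha,x\ra/2}\,\gamma\big(e^{-\ii\chi_1/2-\ii\tilde\omega}+e^{\ii\chi_2/2}\tilde\psi\big).
$$
Lemma \ref{linear} and (F1) now give
$$
\re(\Phi_1+\Phi_2)=e^{t/2}(\pm\hat\rho+dt\wedge\rho).
$$
Here $\rho$ is a structure form, independent of $s$ and $t$, on the dense open set $M^\circ\subset M$ lying over $P^\circ$. Its parity is opposite to that of $\gamma$. As the left-hand side is closed,
\begin{equation}\label{drho}
d\rho=\pm\tfrac12\hat\rho.
\end{equation}
Since $\gamma$ acts only in the fibre directions, the metric of $\rho$ is $D^2u+ds^2+g_T(x)$, with $g_T(x)$ an invariant metric on $T$. Its $B$-field $B$ is a function of $x$ with values in $\Lambda^2\tor^*$. Moreover, up to a non-zero constant,
\begin{equation}\label{vol}
{\mathcal Q}(\rho)=e^{-\la\alpha,x\ra}\,dx\wedge ds\wedge{\rm vol}_T.
\end{equation}

It remains to extend the structure to $M$. Fix $q\in\partial\Delta$ and use the coordinates of a chart at $q$, so that $e^i=a_i$ and $e_j=b_j$. From now on $i\in I$ and $j\in J$. Choose angular coordinates $\vartheta$ on $T$ such that $\partial/\partial\vartheta_i=\bar a_i$ and $\partial/\partial\vartheta_j=\bar b_j$. The functions
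$$
z_i=e^{(p_i+\ii\vartheta_i)/2},\qquad w_j=e^{-(x_j+\ii\vartheta_j)/2},
$$
together with the remaining $X_k$ and $\vartheta_k$, are smooth coordinates on $\R\times M$ over a neighbourhood of $q$.

The $e^i$ and $e_j$ span an isotropic subspace which meets $\kk$ trivially. We may therefore change the complement of $\kk$ so that it contains them. This multiplies all our forms by $e^{B_q}$, for a constant $B_q\in\Lambda^2\tor^*$. After this change, $e^i=\partial/\partial\vartheta_i$ and $e_j=\partial/\partial\vartheta_j$. An element of $\V$ orthogonal to all of these has no component along $d\vartheta_i$ or $d\vartheta_j$, so it is a smooth section of $TM\oplus T^*M$ over $q$. This applies to $e_i-d\vartheta_i$, to $e^j-d\vartheta_j$, and to $e_k,e^k$ for $k\notin I\cup J$.

The form $s_1'=\prod_Je_j\cdot s_1$ is annihilated by all $e^i$ and $e_j$, so it is smooth. Since $s_1=\pm\prod_Je^j\cdot s_1'$, we have
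$$
\Xi_1=\pm\prod_{k\notin J}(1-\ii\,dX_k\wedge e_k\cdot)\prod_J(e^j-\ii\,dx_j)\cdot s_1'.
$$
The factors of the first product are smooth, because $dx_i\wedge d\vartheta_i$ is smooth. Next, $w_j(e^j-\ii\,dx_j)$ equals $2\ii\,dw_j$ plus a smooth section. Finally, the exponential factor in $\Phi_1$ is $\prod_Jw_j$ times a smooth function. Thus $\Phi_1$ is smooth.

The same argument applies to $\Phi_2$, with $I,X,w$ exchanged with $J,p,z$. Here $dp_j\wedge d\vartheta_j$ is smooth because $p_j-d_j$ is a smooth multiple of $|w_j|^2$, and the exponential factor is $\prod_Iz_i$ times a smooth function.

So $e^{B_q}\wedge\rho$ extends smoothly over $q$. Since $\la\alpha,b_j\ra=1$, the form \eqref{vol} extends to a volume form on $M$. By (F2), the extension of $e^{B_q}\wedge\rho$ is a structure form. By (F1), both $B+B_q$ and $\rho'=e^{-B}\wedge\rho$ are smooth over $q$. Therefore $\rho'$ is a structure form on $M$ with trivial $B$-field, and $H=dB$ is a smooth closed $3$-form on $M$. Equation \eqref{drho} becomes
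$$
d\rho'+H\wedge\rho'=\pm\tfrac12\hat\rho'.
$$
If $H$ were zero, the metric would be Ricci-flat by (F3), and the Killing fields generated by $T$ would be parallel. This is impossible, as some of them have zeros.
\end{proof}

\section{Compact examples of even and odd type}

In this section $V=\R\times\R^{n-1}$ has coordinates $(x_0,x')$, and we take $\alpha=dx_0$ and $\beta=\partial/\partial x_0$. Condition (D2) says that $a_i=(1,a_i')$ and $b_j=(1,b_j')$. Condition (D1) says that the convex hull of the $b'_j$ is $\{b':1+\la a_i',b'\ra\ge0\mbox{ for all }i\}$.

\begin{theorem}\label{main}
{\rm (a)} For every $k\ge0$, the manifold $N_k\times S^1$ carries weakly integrable generalized $G_2$-structures of even type and of odd type, each with respect to a closed non-zero $3$-form.

{\rm (b)} For every $k\ge3$ there is a compact simply connected $7$-manifold $M_k$, with $H_2(M_k,\Z)=\Z^k$, carrying a weakly integrable generalized $G_2$-structure of even type with respect to a closed non-zero $3$-form. Its metric is irreducible.
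\end{theorem}

\begin{proof}
(a) Take $n=2$ and
$$
a_i'=-1+\frac{2i}{k+1},\quad c_i=(a_i')^2\quad(0\le i\le k+1),\qquad b'_\pm=\pm1,\quad d_\pm=0.
$$
The lines $\ell_i=0$ are tangent to a parabola, so they are the consecutive edges of $P$. This is a dual pair, and $\Delta$ has $k+4$ facets. Consider the maximal isotropic subspaces
\begin{align*}
\kk_{ev}&={\rm span}\{\tilde\alpha,\ \tilde\beta,\ \partial_{x'}+ds,\ dx'-\partial_s\},\\
\kk_{od}&={\rm span}\{\tilde\alpha,\ \tilde\beta,\ \partial_{x'}+\partial_s,\ dx'-ds\}.
\end{align*}
They meet $W$ in dimensions $1$ and $2$. Both are complementary to $V^*\oplus V$. So in both cases $\tor=V^*\oplus V$, and $\Lambda$ is the direct sum of the lattices generated by the $a_i$ and by $b_\pm$. Any two consecutive $a_i$ form a basis of the first lattice, and $b_\pm$ form a basis of the second. Hence both subspaces are unimodular.

Theorem \ref{construction} gives structures of both types on $Y\times S^1$. In particular $Y$ is spin. By Proposition \ref{topology} it is simply connected with $b_2=k$. By a theorem of Oh \cite{Oh}, a closed simply connected spin $6$-manifold with an effective $T^4$-action and $b_2=k$ is diffeomorphic to $N_k$.

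(b) Take $n=3$ and $r=k-2\ge1$. Put
$$
a_1'=-\frac{r}{2r+1}(1,1),\qquad a_2'=a_1'+(1,0),\qquad a_3'=a_1'+(0,1),\qquad c_i=0.
$$
Let $\nu_j$ run over the $r+3$ points
$$
(1,0),\quad(0,1),\quad(0,0),\quad(-1,-1),\quad\dots,\quad(-r,-r),
$$
and put $b_j'=\frac{2r+1}r\nu_j$ and $d_j=|\nu_j|^2$. The convex hull of the $\nu_j$ is the triangle with vertices $(1,0)$, $(0,1)$, $(-r,-r)$. For each of these three vertices, $1+\la a_i',b_j'\ra$ vanishes for two values of $i$ and is positive for the third. So (D1) holds.

The vertices of $Q$ correspond to the cells of the Delaunay subdivision of the $\nu_j$, in which every $\nu_j$ is a vertex. No four of the points are in convex position, so the cells are triangles. They contain no further lattice points, and so are unimodular by Pick's formula. Thus $Q$ is simple, $(P,Q)$ is a dual pair, and $\Delta$ has $r+6$ facets.

Let $\perp$ denote rotation by a right angle in $\R^2$. Define a map $V^*\oplus V\to\R^4$ by
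$$
(\xi_0,\xi')+(x_0,x')\longmapsto\Big(\xi'+\frac r{2r+1}\,x'^\perp,\ \xi_0,\ x_0\Big).
$$
Its kernel is an isotropic plane, because $\la x'^\perp,x'\ra=0$, and is orthogonal to $\tilde\alpha$ and $\tilde\beta$. Let $\kk$ be spanned by this plane, $\tilde\alpha$ and $\tilde\beta$. Then $\kk\cap W=\R\tilde\beta$, and the map identifies $\tor$ with $\R^4$ in such a way that
$$
\bar a_i=(a_i',1,0),\qquad\bar b_j=(\nu_j^\perp,0,1).
$$
The lattice $\Lambda$ is generated by $\Z^2\times\{0\}$, $\bar a_1$ and $(0,0,0,1)$. The three $\bar a_i$ together with any one $\bar b_j$ form a basis. So do the three $\bar b_j$ of a Delaunay triangle together with any one $\bar a_i$. At each point of $\Delta$, the set $J$ is contained in a Delaunay triangle and $|I|+|J|\le3$. Hence $\kk$ is unimodular. Theorem \ref{construction} and Proposition \ref{topology} give a structure of even type on the simply connected manifold $M_k=Y$, with $H_2=\Z^{r+2}$.

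We finally show that the metric is irreducible. The orbit over a vertex of $\Delta$ is a circle, and it is a component of the fixed set of a $3$-dimensional subtorus. Any torus of isometries containing $T$ preserves this circle. The stabilizer of a point of the circle embeds in $O(7)$, so such a torus has dimension at most $4$. Thus $T$ is a maximal torus of the isometry group.

If $M_k$ were a Riemannian product $M'\times M''$, we would therefore have $T=T'\times T''$ and $\Delta=M'/T'\times M''/T''$. Neither factor is a point, since $M_k$ is simply connected. So $\Delta$ would be a prism, and a prism with at least $7$ facets has no triangular facet. But the facet of $\Delta$ belonging to $\nu_j=(0,0)$ is a triangle. Indeed, this is an interior point whose only neighbours are $(1,0)$, $(0,1)$ and $(-1,-1)$. By de Rham's theorem the metric is irreducible.
\end{proof}

\begin{rem}{\rm
Part (a) is optimal among products of a circle with a closed simply connected $6$-manifold $N$ having an effective $T^4$-action. By Oh's theorem, $N\times S^1$ carries a weakly integrable structure, of either prescribed type, if and only if $N$ is spin.}
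\end{rem}

\section{Link with strong $G_2T$-structures and Hermitian structures in dimension 6}

By (F3), the spinor $\Psi_+$ of each of our examples defines a $G_2$-structure preserved by a connection whose torsion is the closed $3$-form $H$. So Theorem \ref{main}(b) has the following consequence.

\begin{cor}\label{strong}
For every $k\ge3$ there is a compact simply connected $7$-manifold with $b_2=k$ carrying a strong $G_2T$-structure, with non-zero torsion, whose metric is not locally a Riemannian product.
\end{cor}

The examples of Theorem \ref{main}(a) induce a Hermitian structure on the $6$-dimensional factor.

\begin{theorem}\label{BHE}
For every $k\ge0$, the manifold $N_k$ has a non-K\"ahler Bismut Hermitian--Einstein structure.
\end{theorem}

\begin{proof}
We keep the notation of the proof of Theorem \ref{construction}, with $Y=N_k$. On ${\mathcal B}\times T$ the closed forms $\Phi_1,\Phi_2$ are multiples of the images under $\gamma$ of the pure spinors of a K\"ahler structure. By \eqref{MA4} they have the same norm. Up to the local factors $e^{B_q}$, they extend smoothly to $\R^2\times Y$, and their norm stays non-zero by \eqref{vol}. So they define a generalized K\"ahler structure on $\R^2\times Y$, with metric $dt^2+ds^2+g_Y$ and $3$-form $H$.

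By \cite{Gua} there is then an orthogonal complex structure $\mathcal I$ with $\nabla^+{\mathcal I}=0$. Since the two closed pure spinors have equal norms, its Bismut--Ricci form vanishes (see \cite[Section 2.1]{ABSU}). The structure $\mathcal I$ is invariant under $T$ and under translations in $s$ and $t$.

Put $\xi_1={\mathcal I}\partial_t$ and $\xi_2={\mathcal I}\partial_s$. In the K\"ahler model the lifts of these fields to the generalized metric are constant elements of $\V$, because $U$ is quadratic in $s$ and $t$. So $\xi_1$ and $\xi_2$ are generated by elements of $\tor$. In particular they are tangent to $Y$, commute, and preserve $\mathcal I$. They are orthonormal and $\nabla^+$-parallel, since $\partial_t$ and $\partial_s$ are.

Let ${\mathcal D}=TY\cap{\mathcal I}\,TY$ be their orthogonal complement in $TY$. Define $\mathcal J$ on $Y$ by ${\mathcal J}\xi_1=\xi_2$, ${\mathcal J}\xi_2=-\xi_1$ and ${\mathcal J}={\mathcal I}$ on $\mathcal D$. The bundle ${\mathcal D}^{1,0}$ is involutive and is preserved by $\xi_1$ and $\xi_2$, so $\mathcal J$ is integrable. Moreover $\nabla^+{\mathcal J}=0$. Hence $\nabla^+$ is the Bismut connection of $(g_Y,{\mathcal J})$, and its torsion $H$ is closed and non-zero. Its curvature annihilates $\partial_t,\partial_s,\xi_1,\xi_2$. So the Bismut--Ricci forms of $\mathcal J$ and $\mathcal I$ agree on $Y$, and both vanish.
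\end{proof}

\end{document}
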